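\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Bulk Limits for the $\beta$-Plancherel Measure]{Bulk Limits for the $\beta$-Plancherel Measure and Uniqueness for the Lattice Log-Gas}
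\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Borodin, Okounkov and Olshanski proved that the boundary of a Plancherel
random diagram converges, at each bulk point, to a discrete sine process.
We prove a bulk limit theorem for the weights \((f^\lambda)^\beta\), for
every \(\beta>0\), at fixed size and without averaging over the position.
The limit exists at every bulk point when \(\beta\le8\), and outside an
explicit finite set in general. It is the tempered Gibbs state of the
lattice log-gas. We show that this state is unique, with no assumption of
translation invariance, if the density is irrational or equals \(p/q\)
with \(\beta\le2q^2\). The same limit is obtained for discrete Coulomb
gases in a general potential.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let \(f^\lambda\) be the number of standard Young tableaux of shape
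\(\lambda\). For \(\beta>0\), the \(\beta\)-Plancherel measure of Baik and
Rains \cite{BR} is
\begin{equation}\label{eq:measure}
 \PP_{N,\beta}(\lambda)=\frac{(f^\lambda)^\beta}{\cZ_{N,\beta}},\qquad
 \cZ_{N,\beta}=\sum_{\lambda\vdash N}(f^\lambda)^\beta .
\end{equation}
The Plancherel measure, \(\beta=2\), is understood on three scales. The
diagram has a limit shape with Gaussian fluctuations \cite{LS,VK85,IO}.
Its first rows have Tracy--Widom fluctuations \cite{BDJ,BOO,Jo}. On the
scale of single boxes, its boundary converges to the discrete sine process
\cite{BOO}. For the Gelfand measure, \(\beta=1\), the first two scales were
treated by M\'eliot \cite{Meliot} and Baik and Rains \cite{BR}, and the
Poissonized measure has Pfaffian correlations \cite{Rains,BBNV}. Han and
Xiong \cite{HX1} studied the Gelfand measure by a difference operator and
proposed the whole family \eqref{eq:measure} as the next problem. They
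proved in \cite{HX2} that the limit shape does not depend on \(\beta>0\).

We treat the third scale for general \(\beta\). Here the lattice survives
in the limit, and the arithmetic of the local density enters the theorem.
No determinantal or Pfaffian formula is available in this generality. The
discrete loop equations of \cite{BGG,GH} concern a different interaction,
built from Gamma functions, and are not expected to hold for
\eqref{eq:measure}; see \cite[Section~2]{AE}. We identify the limit
through its conditional probabilities.

\subsection{Diagrams, particles and Gibbs states}

A \emph{configuration} is an element \(\eta\) of \(\{0,1\}^\Z\). Site \(i\)
carries a particle if \(\eta_i=1\) and a hole otherwise. Put
\((\tau_k\eta)_i=\eta_{i+k}\). A partition \(\lambda\) is encoded by the
configuration \(\eta(\lambda)\) with particles at \(\lambda_j-j\),
\(j\ge1\). Adding a box of content \(i\) changes \((\eta_{i-1},\eta_i)\)
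from \((1,0)\) to \((0,1)\). The limit shape corresponds to the particle
density
\[
 \varrho(x)=\frac1\pi\arccos\frac x2\quad(|x|\le2),\qquad
 \varrho(x)=\mathbf 1_{\{x<0\}}\quad(|x|>2).
\]

Fix \(\rho\in(0,1)\). The \emph{height function} of \(\eta\) is given by
\(u_0=0\) and \(u_i-u_{i+1}=\eta_i-\rho\). We call \(\eta\)
\emph{\(\rho\)-tempered} if \(\sum_{j\ne0}|u_j|/j^2<\infty\). Since \(u\)
is Lipschitz, this implies \(u_j=o(|j|)\). With \(\ell_r=\log(1+1/r)\), put
\[
 F_i^R(\eta)=\sum_{r=1}^R\ell_r(\eta_{i+r}-\eta_{i-1-r}),\qquad
 F_i=\lim_{R\to\infty}F_i^R .
\]
The limit exists for tempered \(\eta\), by summation by parts. It does not
depend on \(\eta_{i-1}\) and \(\eta_i\). The formal product of
\(|a-b|^\beta\) over all pairs of particles is multiplied by
\(e^{-\beta F_i}\) when a particle moves from \(i-1\) to \(i\).

\begin{definition}[Gibbs states of the lattice log-gas]\label{def:gibbs}
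Put \(\varphi(s)=\min(1,e^{-\beta s})\). A \((\beta,\rho)\)-Gibbs state is
a probability measure \(\mu\), carried by the \(\rho\)-tempered
configurations, such that
\begin{equation}\label{eq:gibbs}
 \int G\,\eta_{i-1}(1-\eta_i)\,\varphi(F_i)\dd\mu
 =\int G\,(1-\eta_{i-1})\eta_i\,\varphi(-F_i)\dd\mu
\end{equation}
for all \(i\) and all functions \(G\) of finitely many sites other than
\(i-1,i\). The pair \((\beta,\rho)\) is \emph{resonant} if \(\rho=p/q\) in
lowest terms and \(\beta>2q^2\).
\end{definition}

Thus, given all other sites, the odds of \((0,1)\) against \((1,0)\) at
\((i-1,i)\) are \(e^{-\beta F_i}\).

\subsection{Uniqueness for the lattice log-gas}

\begin{theorem}[Uniqueness]\label{thm:unique}
If \((\beta,\rho)\) is not resonant, there is exactly one
\((\beta,\rho)\)-Gibbs state \(\mu_{\beta,\rho}\). It is translation
invariant and tail trivial. The variance of \(\eta_1+\dots+\eta_n\) is
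unbounded in \(n\) and is \(O(\log^2n)\).
\end{theorem}

The lattice log-gas goes back to Gaudin \cite{Gaudin}, who solved it on a
ring for \(\beta=1,2,4\). On the basis of renormalization arguments and
simulations, Narayan and Shastry \cite{NS} predicted that at density
\(1/2\) it crystallizes for \(\beta>8\). Theorem~\ref{thm:unique} covers
the entire predicted fluid phase, including the critical point. We do not
prove that uniqueness fails at every resonant pair.

For the log-gas on the real line, the bulk limit is the
\(\mathrm{Sine}_\beta\) process \cite{VV,BEY}. Its
Dobrushin--Lanford--Ruelle (DLR) equations were established in \cite{DHLM},
and their uniqueness is the subject of the recent papers
\cite{Assiotis,CL}. The continuous displacements of particles available on
the line have no counterpart on \(\Z\).

\subsection{The bulk limit of the \texorpdfstring{\(\beta\)}{beta}-Plancherel measure}

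Put
\[
 \mathcal X_\beta=\{2\cos(\pi p/q):\ 0<p<q,\ 2q^2<\beta\}.
\]
This set is finite. It is empty for \(\beta\le8\), equals \(\{0\}\) for
\(8<\beta\le18\), and equals \(\{0,\pm1\}\) for \(18<\beta\le32\).

\begin{theorem}[Bulk limit]\label{thm:bulk}
Fix \(\beta>0\) and \(x\in(-2,2)\setminus\mathcal X_\beta\). Let \(k_N\) be
integers with \(k_N/\sqrt N\to x\). Under \(\PP_{N,\beta}\),
\[
 \tau_{k_N}\eta(\lambda)\longrightarrow\mu_{\beta,\varrho(x)}
 \qquad\text{in distribution.}
\]
For finitely many such sequences whose mutual distances tend to infinity,
the convergence is joint and the limits are independent. If
\(x\in\mathcal X_\beta\), every subsequential limit is a
\((\beta,\varrho(x))\)-Gibbs state.
\end{theorem}

For \(\beta=2\), comparison with \cite{BOO} identifies \(\mu_{2,\rho}\) as
the discrete sine process. We know of no earlier bulk limit theorem for
\eqref{eq:measure} with \(\beta\notin\{1,2\}\).
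Remark~\ref{rem:skew} extends the theorem to a fixed inner diagram, as in
\cite{HX1}. The proof also gives, for every \(\beta>0\),
\begin{equation}\label{eq:ratio}
 \cZ_{N+1,\beta}/\cZ_{N,\beta}\sim N^{\beta/2}.
\end{equation}
At \(\beta=1\) this is the classical ratio asymptotic for the numbers of
involutions.

\subsection{Discrete Coulomb gases}

Let \(V\in C^1[0,1]\), and let \(0<n<t\) be integers. The discrete Coulomb
gas (compare \cite{Jo0}) gives an \(n\)-element subset \(\mathsf X\) of
\(\{0,\dots,t-1\}\) a probability proportional to
\begin{equation}\label{eq:coulomb}
 \prod_{\substack{a,b\in\mathsf X\\a<b}}(b-a)^\beta
 \prod_{a\in\mathsf X}e^{-\beta tV(a/t)} .
\end{equation}
Its equilibrium density \(\varrho_{n/t}\) minimizes
\(-\frac12\iint\log|y-y'|f(y)f(y')+\int Vf\) over \(f:[0,1]\to[0,1]\) with
\(\int f=n/t\). Bulk universality at \(\beta=2\) is proved in \cite{BKMM}.

\begin{theorem}[Universality]\label{thm:coulomb}
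Let \(t\to\infty\), \(n=n(t)\), and \(k_t/t\to x\in(0,1)\). Suppose that
\(\varrho_{n/t}(y)\to\rho\in(0,1)\) as \(t\to\infty\) and \(y\to x\). If
\((\beta,\rho)\) is not resonant, then under \eqref{eq:coulomb} the
configuration \(\tau_{k_t}\eta\) converges in distribution to
\(\mu_{\beta,\rho}\).
\end{theorem}

When \(n/t\) is constant, the hypothesis says that the equilibrium density
is continuous at \(x\) and lies strictly between \(0\) and \(1\) there.

\subsection{Method and organization}

Section~\ref{sec:heights} rewrites the gas as a ferromagnetic height model
with couplings of order \(r^{-2}\). It is a relative of the discrete
Gaussian chain \cite{KH,FZ,Garban,CELR}. Section~\ref{sec:conc} bounds the
height fluctuations on each scale. Section~\ref{sec:compare} compares two
states and reduces uniqueness to delocalization. The exchange of two height
functions and the log-concavity of a single height come from Sheffield's
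theory of random surfaces \cite{Sheffield}; see also \cite{CPST}. To use
them with long-range couplings, we search for an interval on which the
whole exterior field has one sign. Section~\ref{sec:deloc} proves
delocalization by an energy--entropy argument of the type introduced by
Thouless \cite{Thouless}; see also \cite{ACCN}. Our defect is created by
moving a short word across the configuration.

Section~\ref{sec:energy} derives an exchange inequality from the
Vershik--Kerov formula. Section~\ref{sec:local} turns it into a local law,
valid down to the lattice scale, without loop equations.
Section~\ref{sec:limits} removes the size constraint and proves the limit
theorems. Section~\ref{sec:conclusion} lists the remaining questions.
Constants \(c,C>0\) may change from line to line. They may depend on
\(\beta\), and from Section~\ref{sec:deloc} onward on the other fixed data.

\section{Height functions and Gibbs states}\label{sec:heights}

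Put \(J(\pm1)=1\) and \(J(r)=\log\frac{r^2}{r^2-1}\) for \(|r|\ge2\). For
\(r\ge1\),
\begin{equation}\label{eq:J}
 r^{-2}\le J(r)\le2r^{-2},\qquad cr^{-3}\le J(r)-J(r+1)\le Cr^{-3}.
\end{equation}
We allow a height function to be shifted by an integer, which does not
change \(\eta\). Thus \(u_i\in\Z+\rho i\) and
\(u_i-u_{i+1}\in\{-\rho,1-\rho\}\). We write \(\bar u_B\) for the average of
\(u\) over a finite interval \(B\subset\Z\). The formal energy is
\[
 \cH(u)=\frac12\sum_{i<j}J(j-i)(u_i-u_j)^2 .
\]
If two tempered height functions differ at finitely many sites, the
termwise difference of their energies converges absolutely.

For a finite interval \(I\), let \(\cF_I\) be generated by the differences
\(u_i-u_j\) with \(i,j\notin I\). For tempered \(\omega\), let
\(\gamma_I(\cdot\mid\omega)\) be the law proportional to \(e^{-\beta\cH}\)
on the height functions equal to \(\omega\) outside \(I\).

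\begin{lemma}[DLR equations]\label{lem:dlr}
A measure carried by tempered configurations is a Gibbs state if and only
if its conditional law given \(\cF_I\) is \(\gamma_I\) for every finite
interval \(I\).
\end{lemma}
\begin{proof}
Changing \((\eta_{i-1},\eta_i)\) from \((1,0)\) to \((0,1)\) raises \(u_i\)
by one. Before this change, \(u_{i-1}+u_{i+1}=2u_i+1\). Since
\(\ell_{r-1}-\ell_r=J(r)\) for \(r\ge2\), summation by parts gives
\[
 F_i=\sum_{|r|\ge2}J(r)\bigl(u_i+\tfrac12-u_{i+r}\bigr).
\]
This is the change of \(\cH\), because the changes of the two
nearest-neighbour terms cancel. Any two height functions that agree outside
\(I\) are connected by such moves and their inverses inside \(I\).
\end{proof}

Call a Gibbs state \emph{pure} if it is a weak limit of measures
\(\gamma_{I_n}(\cdot\mid\omega_n)\) with \(I_n\uparrow\Z\). Translates of
pure states are pure.

\begin{lemma}[Decomposition]\label{lem:pure}
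Let \(\mu\) be a Gibbs state and \(\mathcal T=\bigcap_I\cF_I\). The
conditional laws of \(\mu\) given \(\mathcal T\) are almost surely pure
Gibbs states.
\end{lemma}
\begin{proof}
They are tempered almost surely. They satisfy the countably many DLR
equations because \(\mathcal T\subseteq\cF_I\). Reverse martingale
convergence shows that they are weak limits of the kernels
\(\gamma_{[-n,n]}\).
\end{proof}

\begin{lemma}[Truncation]\label{lem:trunc}
Suppose that \(\mu(|u_j|)\le C_0|j|^{19/20}\) for all \(j\), where
\(u_0=0\). Then \(\mu\) is carried by tempered configurations, and
\(\mu(|F_i-F_i^R|)\le C_iC_0R^{-1/20}\). For fixed \(C_0\), the Gibbs states
satisfying this hypothesis form a weakly closed set.
\end{lemma}
\begin{proof}
The first claim is immediate. Summation by parts gives
\[
 |F_i-F_i^R|\le \frac CR\bigl(|u_{i+R+1}|+|u_{i-R-1}|\bigr)
   +C\sum_{|r|>R}\frac{|u_{i+r}|}{r^2},
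\]
which proves the second. Since \(\varphi\) is bounded and Lipschitz,
\eqref{eq:gibbs} then passes to weak limits.
\end{proof}

\section{Concentration and log-concavity}\label{sec:conc}

A function \(W\ge0\) on \(\Z^d\) is \emph{log-supermodular} if
\(W(v)W(v')\le W(v\vee v')W(v\wedge v')\). This property is preserved by
products. It holds for \(e^{-f(v_i-v_j)}\) when \(f\) is convex, with the
value \(+\infty\) allowed.

\begin{lemma}[Classical inequalities; \cite{FKG,AD,BMM,Griffiths}]
\label{lem:classical}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Increasing functions are nonnegatively correlated under a
log-supermodular law.
\item If \(f_1,\dots,f_4\ge0\) and
\(f_1(v)f_2(v')\le f_3(v\vee v')f_4(v\wedge v')\) for all \(v,v'\), then
\((\sum f_1)(\sum f_2)\le(\sum f_3)(\sum f_4)\).
\item The atoms of a log-concave law on \(\Z\) with variance \(s^2\) are at
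most \(C/(1+s)\).
\item In a finite Ising model with couplings and fields in \([0,\infty]\),
each spin has nonnegative mean.
\end{enumerate}
\end{lemma}

Parts (i) and (ii) extend from finite boxes to \(\Z^d\) by exhaustion.

\begin{proposition}[Fluctuations on one scale]\label{prop:conc}
The following hold for every pure state, with \(C\) depending only on
\(\beta\).
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If \(B'\subseteq B\) are intervals and \(|B'|\ge|B|/4\), then
\(\Var(\bar u_{B'}-\bar u_B)\le C\).
\item For any site \(i\), interval \(B\) and \(M\ge1\), the variable
\(X=u_i-\bar u_B\) satisfies
\[
 \sqrt{\Var X}\,\sup_{x\in\R}\PP(|X-x|\le M)\le CM .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Both statements concern finitely many occupation variables. It suffices to
prove them for \(\gamma_I(\cdot\mid\omega)\) with \(I\supseteq B\cup\{i\}\).

Replace the exterior heights by \(\omega+n\), with \(n\in\Z\) a new
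coordinate. Let \(W(v)\), for \(v=((u_j)_{j\in I},n)\), be the
\(\gamma_I\)-probability of \(u-n\). It is invariant under adding \(1\) to
every coordinate. It is a product of factors \(e^{-f}\), where each \(f\)
is a convex function of a difference of two coordinates. For \(y\in\R\) put
\[
 W_y(v)=W(v)\exp\bigl(-\tfrac\beta2(y-\bar u_B)^2\bigr),
\]
and let \(\pi_y\) be the law proportional to \(W_y\). With \(L=|B|\),
\[
 (y-\bar u_B)^2=\frac1L\sum_{j\in B}(y-u_j)^2
       -\frac1{L^2}\sum_{\substack{j,j'\in B\\j<j'}}(u_j-u_{j'})^2 .
\]
The last sum is absorbed by the couplings \(J(j'-j)\ge L^{-2}\). Hence
\(W_y(v)\) is log-supermodular jointly in \((v,y)\). By
Lemma~\ref{lem:classical}(i), \(\pi_y\) increases stochastically with
\(y\). Also, \(\pi_{y+1}\) is \(\pi_y\) shifted by one.

Sample \(u\) from \(\gamma_I\) and put \(Y=\bar u_B+\mathsf g\), where
\(\mathsf g\) is an independent centered Gaussian variable of variance
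\(1/\beta\). Subtract \(\lfloor Y\rfloor\) from all heights and from \(Y\).
Given that the new value of \(Y\) is \(y\in[0,1)\), the new heights have
law \(\pi_y\).

For (a), let \(p=\lceil4/\beta\rceil\) and \(|s|\le1\). The tilt of
\(\pi_y\) by \(e^{s\bar u_{B'}}\) is log-supermodular. The functions
\(\beta p\,\bar u_B\mp s\bar u_{B'}\) are increasing, so this tilt lies
stochastically between \(\pi_{y-p}\) and \(\pi_{y+p}\). Therefore
\[
 \Bigl|\frac{\mathrm d}{\mathrm ds}\log\pi_y\bigl(e^{s\bar u_{B'}}\bigr)
       -\pi_y(\bar u_{B'})\Bigr|\le p\qquad(|s|\le1).
\]
Integration bounds the two exponential moments of
\(\pm(\bar u_{B'}-\pi_y(\bar u_{B'}))\) by \(e^p\). The means
\(\pi_y(\bar u_{B'})\), \(0\le y\le1\), lie in an interval of length one.
So \(\bar u_{B'}-Y=\bar u_{B'}-\bar u_B-\mathsf g\) has bounded variance,
which proves (a).

For (b), let \(p_y(j)\) be the sum of \(W_y\) over \(\{u_i=j+\rho i\}\).
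Lemma~\ref{lem:classical}(ii) gives \(p_0(j+1)p_1(j)\le p_1(j+1)p_0(j)\).
Since \(p_1(j)=p_0(j-1)\), the positive sequence \(p_0\) is log-concave.
Let \(s^2\) be the variance of \(u_i\) under \(\pi_0\). For \(0\le y\le1\),
the law \(\pi_y\) lies between \(\pi_0\) and its shift by one. The quantile
coupling therefore places \(X-\mathsf g=u_i-Y\) within distance \(2\) of a
variable with the \(\pi_0\)-law of \(u_i\). Hence \(\Var X\le(s+2)^2\), and
Lemma~\ref{lem:classical}(iii) gives
\[
 \PP(|\mathsf g|\le1)\,\PP(|X-x|\le M)
 \le\PP(|X-\mathsf g-x|\le M+1)\le\frac{CM}{1+s}.\qedhere
\]
\end{proof}

Applying (a) along nested intervals gives the following bound.

\begin{corollary}[Fluctuations across scales]\label{cor:chain}
If intervals \(B'\) and \(B''\) lie in an interval of length \(n\), then in
every pure state
\[
 \sqrt{\Var(\bar u_{B'}-\bar u_{B''})}
 \le C\log(2n/|B'|)+C\log(2n/|B''|).
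\]
\end{corollary}

\section{Comparison of two Gibbs states}\label{sec:compare}

Call two pure \((\beta,\rho)\)-states \(\mu,\mu'\) \emph{aligned} if the
two averages
\[
 \frac1n\sum_{j=1}^n\bigl(\mu(u_{\pm j}-u_0)-\mu'(u_{\pm j}-u_0)\bigr)
\]
have a common finite limit as \(n\to\infty\). Dominated convergence gives
\(\mu(u_j-u_0)=o(|j|)\). It follows by telescoping that \(\mu\) is aligned
with each translate \(\tau_m\mu\). Two translation-invariant pure states are
aligned, since all their mean increments vanish.

In this section \(\mu,\mu'\) are aligned, \(u,u'\) are independent samples,
and \(L\) is a power of two. Put \(A=(2L,3L]\) and
\[
 \phi=u-u',\qquad \psi=\phi-\lfloor\bar\phi_A\rfloor,\qquad
 X_L=u_0-\bar u_A,\qquad X_L'=u'_0-\bar u'_A .
\]
The sequence \(\psi\) is integer-valued and does not depend on the
normalizations of \(u,u'\). The threshold \(L_0\) below may depend on the
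pair \((\mu,\mu')\). It is essential that the constants \(C\) do not.

\subsection{An interval with a nonnegative exterior field}

\begin{lemma}[Partial sums]\label{lem:sums}
Let \(T_n=\psi_1+\dots+\psi_n\). For \(L\ge L_0\),
\[
 \E\max_{n\le3L}|T_n|\le CL,\qquad
 \E|T_n|\le Cn\log(2n/L)\quad(n\ge L).
\]
The same bounds hold for \(\psi_{-1}+\dots+\psi_{-n}\).
\end{lemma}
\begin{proof}
The integer part changes \(T_n\) by at most \(n\). By alignment, the mean
of \(\sum_{j=1}^n(\phi_j-\bar\phi_A)\) has modulus at most \(n+L\) for all
\(n\), once \(L\) is large. It remains to bound the centered sums.
Corollary~\ref{cor:chain} gives the second estimate directly. It also shows
that the sum over a dyadic block of length \(l\) in \([1,4L]\) has standard
deviation at most \(Cl\log(8L/l)\). Each interval \([1,n]\) is a union of
dyadic blocks of distinct lengths. The expected maximum is thus at most
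\[
 \sum_{l\le4L\text{ dyadic}}(4L/l)^{1/2}\,Cl\log(8L/l)\le CL.\qedhere
\]
\end{proof}

Fix an integer \(M\ge1\) and put \(\xi=\psi+M\). Call \(b\in[L,2L]\) a
\emph{good right endpoint} if
\begin{equation}\label{eq:good}
 \xi_{b+1}\ge0,\qquad
 \sum_{j>b}J(j-i)\xi_j\ge0\quad\text{for all }i\in[-2L,b].
\end{equation}
Define good left endpoints in \([-2L,-L]\) by reflection.

\begin{lemma}[Good endpoints]\label{lem:good}
For \(L\ge L_0\), good endpoints exist on both sides with probability at
least \(1-C/M\).
\end{lemma}
\begin{proof}
We treat the right side. Let \(\delta<1/4\) be a small absolute constant.
By Lemma~\ref{lem:sums} and Markov's inequality, with probability at least
\(1-C/(\delta M)\),
\[
 \max_{n\le3L}|T_n|\le\delta ML,\qquad
 \sum_{n>3L}|T_n|n^{-3}\le\delta M/L .
\]
On this event let \(b\) minimize \(T_n+Mn/2\) over \(n\in[L,3L]\).
Comparison with \(n=L\) shows that \(b\le2L\). The sums
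\(S_r=\xi_{b+1}+\dots+\xi_{b+r}\) satisfy \(S_r\ge Mr/2\) for
\(r\le3L-b\), in particular for \(r\le L\). For larger \(r\) we have
\(S_r\ge-|T_{b+r}|-\delta ML\). With \(d=b-i\in[0,4L]\), summation by parts
and \eqref{eq:J} give
\[
 \sum_{j>b}J(j-i)\xi_j=\sum_{r\ge1}S_r\bigl(J(d+r)-J(d+r+1)\bigr)
 \ge\frac{cM}L-\frac{C\delta M}L .
\]
This is positive if \(\delta\) is small enough.
\end{proof}

\subsection{Exchanging the two height functions}

\begin{proposition}[Comparison]\label{prop:compare}
Let \(L\ge L_0\), and let \(M\ge1\) and \(1\le r\le L\) be integers. If
\(f\) takes values in \([0,1]\) and depends only on the sites in
\([-r,r)\), then
\begin{equation}\label{eq:compare}
 |\mu(f)-\mu'(f)|\le3\,\PP(|\psi_0|\le M+r)+C/M .
\end{equation}
Moreover, for every real \(s\),
\begin{equation}\label{eq:dominate}
\begin{aligned}
 \PP(X_L'>s+M+1)&\le\PP(X_L>s)+C/M,\\
 \PP(X_L'<s-M-1)&\le\PP(X_L<s)+C/M .
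\end{aligned}
\end{equation}
\end{proposition}
\begin{proof}
Let \(\mathcal G\) be the event of Lemma~\ref{lem:good}. On \(\mathcal G\),
let \(I\) be the interval between the outermost good endpoints. For a fixed
interval \(I_0\), the event \(\{I=I_0\}\) belongs to
\(\cF_{I_0}\otimes\cF_{I_0}\). Condition on \(I\) and on both exteriors,
and normalize the heights by their values at \(3L\). Put
\(\tilde u=u'+\lfloor\bar\phi_A\rfloor-M\), so that \(\xi=u-\tilde u\).
Inside \(I\), the functions \(u\) and \(\tilde u\) are independent and are
distributed according to their kernels \(\gamma_I\).

Condition further on \(u\vee\tilde u\) and \(u\wedge\tilde u\). Only the
signs \(\sigma_i=\sgn\xi_i\), at the sites of \(I\) with \(\xi_i\ne0\),
remain random. The identity
\[
 2(u_i-u_j)^2+2(\tilde u_i-\tilde u_j)^2
 =(u_i+\tilde u_i-u_j-\tilde u_j)^2+(\xi_i-\xi_j)^2
\]
shows that their weight is proportional to
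\[
 \exp\Bigl(\frac\beta2\sum_{\substack{i,j\in I\\i<j}}
      J(j-i)|\xi_i\xi_j|\sigma_i\sigma_j
   +\frac\beta2\sum_{i\in I}|\xi_i|\sigma_i\sum_{j\notin I}J(j-i)\xi_j\Bigr).
\]
The slope constraints say exactly that adjacent nonzero values of \(\xi\)
have the same sign, also across the two boundary edges of \(I\). By
\eqref{eq:good}, this is an Ising model with couplings and fields in
\([0,\infty]\). Its expectation satisfies \(\langle\sigma_0\rangle\ge0\),
where \(\sigma_0=0\) if \(\xi_0=0\).

For increasing \(F\), the difference \(F(u_0)-F(\tilde u_0)\) is
\(\sigma_0\) times a nonnegative quantity fixed by the conditioning. Since
\(\tilde u_0-\bar u_A\ge X_L'-M-1\), we obtain the first line of
\eqref{eq:dominate}. We also obtain \(\E\sgn(\psi_0+M)\ge-C/M\). Repeating
the argument with \(-\psi\) in place of \(\psi\) gives the second line and
\(\E\sgn(\psi_0-M)\le C/M\).

If \(|\xi_0|>r\), then \(\xi\) has constant sign on \([-r,r]\). In that case
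\(f(u)-f(u')=\sigma_0\bigl(f(u\vee\tilde u)-f(u\wedge\tilde u)\bigr)\),
whose conditional mean has modulus at most \(\langle\sigma_0\rangle\).
Consequently
\[
 |\mu(f)-\mu'(f)|\le\E\sgn(\psi_0+M)+\PP(|\xi_0|\le r)+C/M .
\]
Finally,
\(\sgn(\psi_0+M)\le\sgn(\psi_0-M)+2\cdot\mathbf 1_{\{|\psi_0|\le M\}}\).
This proves \eqref{eq:compare}.
\end{proof}

\begin{corollary}[Dichotomy]\label{cor:dichotomy}
Let \(\mu\) be pure. Either \(\mu\) equals every pure state aligned with
it, or \(\sup_{i,j}\mu((u_i-u_j)^2)<\infty\).
\end{corollary}
\begin{proof}
Suppose first that \(\Var X_L\) is unbounded in \(L\). We have
\(|\psi_0-(X_L-X'_L)|\le1\), and \(X_L,X_L'\) are independent. By
Proposition~\ref{prop:conc}(b), the probability in \eqref{eq:compare} tends
to zero along a subsequence of \(L\). Letting \(M\to\infty\) afterwards
gives \(\mu=\mu'\).

Suppose now that \(\Var X_L\) is bounded. Take \(\mu'=\tau_m\mu\), so that
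\(X'_L\) has the \(\mu\)-law of \(u_m-\bar u_{A+m}\). Chebyshev's
inequality and \eqref{eq:dominate}, with \(s=\E X_L\pm M\), give
\[
 \mu\bigl(|u_m-\bar u_{A+m}-\E X_L|>2M+1\bigr)\le C_\mu/M
 \qquad(L\ge L_0(m)).
\]
The constant \(C_\mu\) does not depend on \(m\). Since \(u_j=o(|j|)\), we
have \(\bar u_{A+m}-\bar u_A\to0\) almost surely as \(L\to\infty\).
Subtracting \(X_L\) therefore yields
\[
 \mu(|u_m-u_0|>3M+2)\le C'_\mu/M\qquad\text{for all }m .
\]
Fix \(M\) so that the right side is at most \(1/2\).
Proposition~\ref{prop:conc}(b), with \(B=\{0\}\), bounds
\(\Var(u_m-u_0)\) uniformly in \(m\). Chebyshev's inequality then bounds
the mean.
\end{proof}

\section{Delocalization and uniqueness}\label{sec:deloc}

\begin{proposition}[Localization forces resonance]\label{prop:deloc}
If a \((\beta,\rho)\)-Gibbs state satisfies
\(\sup_{i,j}\E(u_i-u_j)^2<\infty\), then \((\beta,\rho)\) is resonant.
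\end{proposition}
\begin{proof}
Suppose that \((\beta,\rho)\) is not resonant. There are then integers
\(m\ge1\) and \(n\) such that \(a=n-m\rho\) satisfies
\[
 0<|a|<1,\qquad \beta a^2\le2 .
\]
Indeed, we can take \(|a|=1/q\) when \(\rho=p/q\), and \(|a|\) arbitrarily
small when \(\rho\) is irrational.

\emph{Step 1: a stationary height function.}
Normalize \(u_0=0\). Average the laws of \((u_{k+i})_{i\in\Z}\) over
\(0\le k<K\), and take a subsequential weak limit as \(K\to\infty\). This
gives a stationary square-integrable sequence \((v_i)\). By
Lemma~\ref{lem:trunc}, the law \(\mu\) of its configuration is a Gibbs
state. The forward and backward ergodic averages of \(v\) have a common
limit \(\bar v\). Put
\[
 w_i=v_i-\bar v=\lim_{r\to\infty}\frac1r\sum_{j=1}^r(u_i-u_j).
\]
Then \(w\) is a stationary square-integrable function of \(\eta\), its
ergodic averages vanish, and \(w_i-w_{i+1}=\eta_i-\rho\). Rearranging
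\(\eta\) within a finite interval changes \(w\) only within that interval.

Let \(Q_y\) be the event that \([y,y+m)\) contains exactly \(n\) particles.
The number of particles in this window changes by at most one with \(y\),
and its average is \(m\rho\notin\Z\). It therefore takes both integer values
adjacent to \(m\rho\), so \(p_0=\mu(Q_0)>0\). Let \(E_y\) be the event that
\[
 |\bar w_{(y-r,y]}|<|a|/4\quad\text{and}\quad|\bar w_{(y,y+r]}|<|a|/4
 \qquad\text{for all }r\ge R .
\]
Fix \(R\) so large that \(G_y=Q_y\cap E_y\cap E_{y+m}\) has probability at
least \(p_0/2\). Below, \(y\) ranges over \((-2L,-L]\) and \(z\) over
\([L,2L)\). The ergodic theorem and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:pairs}
 \lim_{L\to\infty}L^{-2}\sum_{y,z}\mu(G_y\cap G_z)\ge p_0^2/4 .
\end{equation}

\emph{Step 2: the energy of two rearrangements.}
On \(G_y\cap G_z\), write the word of \(\eta\) on \([y,z+m)\) as
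\(\mathsf Q\mathsf P\mathsf Q'\), where \(\mathsf Q\) and \(\mathsf Q'\) have
length \(m\). Let \(T^+_{yz}\) replace it by \(\mathsf Q\mathsf Q'\mathsf P\),
and let \(T^-_{yz}\) replace it by \(\mathsf P\mathsf Q\mathsf Q'\). The new
heights \(w^\pm\) satisfy \(|w^\pm_i-w_i|\le m\) for all \(i\), and
\[
 w^\pm_{j\pm m}=w_j\mp a\qquad\text{for }j\in\Pi=[y+m,z].
\]
Also \(w^+=w\) outside \((y+m,z+m)\), and \(w^-=w\) outside \((y,z)\).

Let \(\Delta^\pm\) be the two changes of \(\cH\), and put
\(O=\Z\setminus[y,z+m]\). Pairs within \(O\), and pairs within the
transported interval \(\Pi\), contribute nothing. The pairs meeting one of
the \(2m\) remaining sites have bounded total coupling. The other pairs
contribute
\[
 \frac12\sum_{j\in\Pi,\ i\in O}
 \Bigl(J(j\pm m-i)(w_j-w_i\mp a)^2-J(j-i)(w_j-w_i)^2\Bigr).
\]
By \eqref{eq:J}, the sum of \(|J(j\pm m-i)-J(j-i)|\) over these pairs is
bounded, and the sum of \(J(j-i)\) is \(2\log L+O(1)\). The terms linear in
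\(a\) cancel when the two signs are added. Since \(w\) is stationary and
square-integrable,
\[
 \Delta^++\Delta^-=2a^2\log L+\Theta_{yz},\qquad
 \E\bigl[|\Theta_{yz}|;\,G_y\cap G_z\bigr]\le C .
\]
Let \(G^\pm_{yz}\) be the part of \(G_y\cap G_z\) on which
\(\Delta^\pm\le a^2\log L+K_0\). For a large constant \(K_0\), Markov's
inequality and \eqref{eq:pairs} give
\(\sum_{y,z,\pm}\mu(G^\pm_{yz})\ge cL^2\) for all large \(L\). Each
\(T^\pm_{yz}\) is a permutation of coordinates. The DLR equations and
\(\beta a^2\le2\) therefore give
\begin{equation}\label{eq:images}
 \sum_{y,z,\pm}\mu\bigl(T^\pm_{yz}G^\pm_{yz}\bigr)
 \ge e^{-\beta K_0}L^{-2}\sum_{y,z,\pm}\mu(G^\pm_{yz})\ge c .
\end{equation}

\emph{Step 3: the defects can be located.}
Consider a configuration in \(T^+_{yz}G^+_{yz}\). For \(R\le r\le L\), its
height averages over \((y+m-r,y+m]\) and \((z+m,z+m+r]\) are at distance
less than \(|a|/4\) from \(0\). Its averages over \((y+2m,y+2m+r]\) and
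\((z+m-r,z+m]\) are at distance less than \(|a|/4\) from \(-a\).

Two possible values \(y<y'\) must satisfy \(y'-y<R+m\). Otherwise the
average over \((y+2m,y'+m]\) would be close to both \(0\) and \(-a\). The
same reasoning applies to \(z\), and to \(T^-\). A configuration thus
belongs to at most \(2(R+m)^2\) of the sets in \eqref{eq:images}.

Each of these sets is contained in the event that \(|\bar w_B|\ge|a|/2\)
for some interval \(B\subseteq[-3L,3L]\) of length \(L\). By
\eqref{eq:images}, the probability of this event is bounded below. But it
tends to zero, because the ergodic averages of \(w\) vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
By Corollary~\ref{cor:dichotomy} and Proposition~\ref{prop:deloc}, any two
aligned pure states are equal. So every pure state equals its translates.
Any two pure states are then aligned, hence equal. Lemma~\ref{lem:pure}
gives uniqueness and tail triviality. The variance is \(O(\log^2n)\) by
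Corollary~\ref{cor:chain}, and is unbounded by
Proposition~\ref{prop:deloc}. Existence is proved in
Section~\ref{sec:proof-bulk}, independently of uniqueness.
\end{proof}

\section{Hook energies and partition functions}\label{sec:energy}

\subsection{The Vershik--Kerov decomposition}

Put \(t=\sqrt N\) and \(\rho_t(s)=\varrho(s/t)\). Extend a configuration to
\(\R\) by \(\eta(s)=\eta_{\lfloor s\rfloor}\). For a partition \(\lambda\)
of any size, \(\nu=\eta(\lambda)-\rho_t\) has compact support and integral
zero. Define
\[
 U(s)=-\int\log|s-s'|\,\nu(s')\dd s',\qquad
 D(\nu)=\int U\nu=\frac12\int\frac{|\hat\nu(\zeta)|^2}{|\zeta|}\dd\zeta ,
\]
where \(\hat\nu\) is the Fourier transform. Let \(\Lambda\) be the odd
function with
\(\Lambda'(s)=\mathbf 1_{\{|s|>2t\}}\operatorname{arccosh}(|s|/2t)\). Then
\(\nu\Lambda\ge0\). For \(r\ge1\) put
\[
 \vartheta(r)=\log r-\int_0^1\!\!\int_0^1\log(r+s-s')\dd s\dd s'
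 \in[0,r^{-2}].
\]
Write \(H_\lambda=|\lambda|!/f^\lambda\) for the product of the hook
lengths. The next identity is due to Vershik and Kerov when
\(|\lambda|=N\). We need it for all sizes.

\begin{lemma}[Hook energy; \cite{LS,VK85}]\label{lem:VK}
The energy \(\cE(\lambda)=\log H_\lambda-|\lambda|\log t+t^2/2\) satisfies
\begin{equation}\label{eq:VK}
 \cE=\tfrac12D(\nu)+\int\nu\Lambda+\cR,\qquad
 \cR=\sum_{b<a}\eta_a(1-\eta_b)\,\vartheta(a-b).
\end{equation}
In particular \(\cE\ge\frac12D(\nu)\ge0\).
\end{lemma}
\begin{proof}
Boxes correspond to pairs of a hole \(b\) and a particle \(a>b\), with hook
length \(a-b\). Hence \(\cE=\mathcal I(\eta)+\cR+t^2/2\), where
\[
 \mathcal I(\eta)=\iint_{s'<s}\eta(s)(1-\eta(s'))\log\frac{s-s'}t
 \dd s\dd s' .
\]
Expand this quadratic functional at \(\rho_t\). The constant term has the
classical value \(-t^2/2\), and the quadratic term is \(\frac12D(\nu)\).
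The coefficient of \(\nu(s)\) in the linear term is odd, and its derivative
is \(-\int\rho_t'(s')\log(|s-s'|/t)\dd s'\). Since \(-\varrho'\) is the
arcsine density on \([-2,2]\), this derivative is \(\Lambda'(s)\).
\end{proof}

Put \(\Psi=U+\Lambda\) and \(\Psi_a=\int_a^{a+1}\Psi\). Moving a particle
from \(a\) to a hole \(b\) changes the size by \(b-a\). By \eqref{eq:VK},
it changes the energy by
\begin{equation}\label{eq:jump}
 \Delta_{a\to b}\cE=\Psi_b-\Psi_a+\log|a-b|+O(1).
\end{equation}

\subsection{Changing the size at small cost}

\begin{lemma}[Cheap moves]\label{lem:cheap}
For each \(K\) there are \(c,C>0\) such that the following hold whenever
\(t\) is large and \(\cE(\lambda)\le Kt\).
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item At least \(ct\) boxes with content in \([-t,t]\) can each be added
with \(|\Delta\cE|\le C\). The same holds for removal.
\item For \(1\le|d|\le t/2\), there are at least \(ct\) pairs of a particle
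\(a\) and a hole \(b\) in \([-t,t]\) with \(|b-a-d|\le C\) and
\(|\Delta_{a\to b}\cE|\le C\sqrt{|d|}\).
\end{enumerate}
\end{lemma}
\begin{proof}
Plancherel's theorem and \(\sin^2s\le|s|\) give, for \(r>0\),
\begin{equation}\label{eq:planch}
 \int\Bigl(\int_s^{s+r}\nu\Bigr)^2\dd s+\int\bigl(U(s+r)-U(s)\bigr)^2\dd s
 \le CrD(\nu)\le CKrt .
\end{equation}
Call a window \([a,a+r)\) mixed if it contains a particle and a hole. We
have \(1/3\le\rho_t\le2/3\) on \([-t,t]\). The first term of
\eqref{eq:planch}, with \(r-1\) in place of \(r\), thus shows that at most
\(CKt/r\) windows in \([-t,t]\) are not mixed. Fix an integer \(r\) for
which this is at most \(t/20\).

For at least \(t/3\) sites \(a_0\in[-t/4,t/4]\), the windows starting at
\(a_0\) and at \(a_0+d\) are both mixed. They supply at least \(t/(3r)\)
distinct particle--hole pairs with \(|b-a-d|<r\). By the second term of
\eqref{eq:planch}, at most \(Cr(|d|+r)Kt/T^2\) of these pairs have
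\(|\Psi_b-\Psi_a|>T\). Take \(T\) to be a large multiple of \(\sqrt{|d|}\)
and use \eqref{eq:jump}. This proves (ii).

Two adjacent mixed windows together contain both words \(10\) and \(01\).
This gives at least \(t/(6r)\) corners of each kind. Discarding those with
a large potential difference in the same way proves (i).
\end{proof}

Put \(Z_M=\sum_{\lambda\vdash M}e^{-\beta\cE(\lambda)}\), still with
\(t=\sqrt N\). The normalized weights are \(\PP_M=\PP_{M,\beta}\), with
expectation \(\E_M\).

\begin{lemma}[Partition functions]\label{lem:Z}
There is \(K\) such that, for large \(N\) and \(|M-N|\le2t^{3/2}\),
\begin{equation}\label{eq:typical}
 \PP_M(\cE>Kt)\le e^{-t},\qquad Z_{M\pm1}\ge cZ_M .
\end{equation}
Moreover, \(Z_{N+d}\le e^{C|d|^{2/3}}Z_N\) for every \(d\ge-N\).
\end{lemma}
\begin{proof}
There are \(p(M)\le e^{3\sqrt M}\) partitions of \(M\), and
\(\sum(f^\lambda)^2=M!\). Some \(\lambda\vdash M\) therefore has
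\(H_\lambda^2\le M!\,p(M)\). Stirling's formula gives
\(\cE(\lambda)\le Ct\) in the stated range. So \(Z_M\ge e^{-Ct}\), and the
first bound follows.

Apply Lemma~\ref{lem:cheap} to all \(\lambda\vdash M\) with \(\cE\le Kt\).
Each has at least \(ct\) cheap moves, and each resulting partition arises
at most \(Ct\) times. Part (i) gives \(Z_{M\pm1}\ge cZ_M\). For
\(|M-N|\le t^{3/2}\) and \(1\le|d|\le t/2\), part (ii) then gives
\[
 Z_M\le e^{C\sqrt{|d|}}\max_{|j|\le C}Z_{M+d+j}\le e^{C'\sqrt{|d|}}Z_{M+d}.
\]
For \(|d|\le t^{3/2}\), pass from \(N+d\) to \(N\) in steps of length at
most \(t/2\). The total exponent is at most
\(C(|d|^{1/2}+|d|t^{-1/2})\le C|d|^{2/3}\). For \(|d|>t^{3/2}\), use
\(Z_{N+d}\le p(N+d)\) and \(Z_N\ge e^{-Ct}\).
\end{proof}

\begin{corollary}[Exchange inequality]\label{cor:exchange}
For all integers \(a\ne b\),
\[
 \E_N\bigl[\eta_a(1-\eta_b)(\Psi_a-\Psi_b)_+\bigr]\le C|a-b|^{2/3}.
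\]
\end{corollary}
\begin{proof}
The move \(a\to b\) is injective, so
\(\E_N[\eta_a(1-\eta_b)e^{-\beta\Delta_{a\to b}\cE}]\le Z_{N+b-a}/Z_N\).
By Jensen's inequality,
\[
 \beta\,\E_N\bigl[\eta_a(1-\eta_b)(-\Delta_{a\to b}\cE)_+\bigr]
 \le\log(1+Z_{N+b-a}/Z_N).
\]
Now apply Lemma~\ref{lem:Z} and \eqref{eq:jump}.
\end{proof}

\section{A local law}\label{sec:local}

We use a setting that also covers \eqref{eq:coulomb}. Let \(S\) be an
interval with integer or infinite endpoints. Let \(\eta\) be a random
configuration and \(\rho_t:\R\to[0,1]\) a deterministic function, both zero
outside \(S\). Suppose that \(\nu=\eta-\rho_t\) has integral zero and
support in \([-Ct^2,Ct^2]\). Let \(\Lambda\) be absolutely continuous on
bounded parts of \(S\), and define \(U,D,\Psi\) as before. Assume the
following for large \(t\), with fixed \(x\) and fixed
\(\kappa,\epsilon,K,C>0\).
\begin{enumerate}[label=\textup{(H\arabic*)},leftmargin=*]
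\item The window \(\{|s-xt|\le4\kappa t\}\) lies in \(S\). On it,
\(\Lambda=0\) and \(2\epsilon\le\rho_t\le1-2\epsilon\). On \(S\), we have
\(\nu\Lambda\ge0\) and \(\int_S|\Lambda'(s)|(t+|s|)^{-2}\dd s\le C/t\).
\item \(\PP(D(\nu)>Kt)\le e^{-t}\).
\item \(\E[\eta_a(1-\eta_b)(\Psi_a-\Psi_b)_+]\le C|a-b|^{2/3}\) for all
unit cells \([a,a+1)\), \([b,b+1)\) in \(S\).
\end{enumerate}
By Section~\ref{sec:energy}, these hold for \(\PP_{N,\beta}\) with
\(S=\R\) and any \(x\in(-2,2)\).

\begin{proposition}[Local law]\label{prop:local}
For large \(t\), \(|k-xt|\le\kappa t\) and real \(j\) with \(|j|\ge1\),
\[
 \E\Bigl|\int_k^{k+j}\nu\Bigr|\le C|j|^{19/20}.
\]
\end{proposition}

Put \(g(z)=\int\nu(s)(s-z)^{-1}\dd s\). For \(z=y+\mathrm iL\) with
\(L>0\), put
\[
 P(s)=\frac{L^2}{|s-z|^2},\qquad U(z)=-\int\log|s-z|\,\nu(s)\dd s .
\]
The following weighted positivity plays the part of a loop equation.

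\begin{lemma}[Weighted energy]\label{lem:weighted}
We have
\begin{gather}
 \int P\,\nu\,(U-U(z))\ge\tfrac12L^2|g(z)|^2,\qquad
 4L^2|g(z)|^2\le D(\nu),\label{eq:coercive}\\
 \int P\,(U-U(z))=0,\qquad \int P\,(U-U(z))^2\le\tfrac\pi2LD(\nu).
 \label{eq:poisson}
\end{gather}
\end{lemma}
\begin{proof}
The map \(\omega(s)=(z-s)/(s-\bar z)\) sends \(\R\) to the unit circle. It
satisfies \(2P=1+\re\omega\) and \(P\dd s=\frac L2\dd\arg\omega\). Put
\(\nu_n=\int\omega^n\nu\) and \(a_n=\nu_n/n\). Then \(\nu_0=0\), and
\(1+\omega=2\mathrm iL/(s-\bar z)\) gives \(|a_1|=2L|g(z)|\). From
\[
 |\omega(s)-\omega(s')|=\frac{2L|s-s'|}{|s-z||s'-z|}
\]
and the Fourier series of the logarithm, we get
\[
 U(s)-U(z)=\re\sum_{n\ge1}a_n\overline{\omega(s)}^{\,n},\qquad
 D(\nu)=\sum_{n\ge1}n|a_n|^2 .
\]
This proves \eqref{eq:poisson} and the second bound in
\eqref{eq:coercive}. It also gives
\[
 2\int P\nu\,(U-U(z))=\sum_{n\ge1}n|a_n|^2
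   +\frac12\sum_{n\ge1}(2n+1)\re(a_n\bar a_{n+1}).
\]
Use \(\re(a_n\bar a_{n+1})\ge-\frac12(|a_n|^2+|a_{n+1}|^2)\). All terms
cancel except \(\frac14|a_1|^2\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let \(z=y+\mathrm iL\), with \(|y-xt|\le2\kappa t\) and
\(1\le L\le\kappa t\). Put \(P_a=\int_a^{a+1}P\) and
\[
 Y_z=\frac1L\sum_{a,b}P_aP_b\,\eta_a(1-\eta_b)(\Psi_a-\Psi_b)_+ ,
\]
the sum being over cells in \(S\). Since \(P/(\pi L)\) is a Cauchy density
of scale \(L\), (H3) gives \(\E Y_z\le CL^{5/3}\).

\emph{Step 1: an improving bound.} We claim that
\begin{equation}\label{eq:improve}
 D(\nu)\le Kt\ \text{ and }\ |g(z)|\le\epsilon
 \quad\Longrightarrow\quad L^2|g(z)|^2\le CL^{3/2}+CY_z .
\end{equation}
Let \(\chi\) be the indicator of \([y-\kappa t,y+\kappa t]\), and put
\(\delta=\int P\nu/\int P\chi\). We have \(\int P\nu=L\im g(z)\) and
\(\int P\chi\ge\pi L/2\), so \(|\delta|\le\epsilon\). Hence
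\(\tilde\rho=\rho_t+\delta\chi\) takes values in \([0,1]\), and in
\([\epsilon,1-\epsilon]\) where \(\chi=1\). Put
\[
 p_+=P\eta(1-\tilde\rho),\qquad p_-=P(1-\eta)\tilde\rho .
\]
These functions are supported in \(S\), and \(p_+-p_-=P(\nu-\delta\chi)\).
They have a common integral \(Q\ge\pi\epsilon L/4\).

For a lower bound on \(\int(p_+-p_-)\Psi\), use \(\nu\Lambda\ge0\),
\(\chi\Lambda=0\) and Lemma~\ref{lem:weighted}:
\[
 \int(p_+-p_-)\Psi\ge\tfrac12L^2|g(z)|^2+\delta\int P(1-\chi)(U-U(z)).
\]
Since \(\int P(1-\chi)\le CL^2/t\), the Cauchy--Schwarz inequality and
\eqref{eq:poisson} bound the modulus of the last term by \(CL^{3/2}\).

For an upper bound, write
\[
 \int(p_+-p_-)\Psi
 =\frac1Q\iint p_+(s)p_-(s')\bigl(\Psi(s)-\Psi(s')\bigr)\dd s\dd s'
 \le CY_z+C\int_SP|\Psi'| .
\]
Here we replaced \(\Psi\) by its cell averages, and used that \(P\) varies
by a bounded factor on a cell. By (H1), \(\int_SP|\Lambda'|\le CL^2/t\le CL\).
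The boundary values of \(g\) are \(U'+\mathrm i\pi\nu\), and \(g\) belongs
to the Hardy space \(H^2\). The Poisson formula for \(\re g^2\) gives
\[
 \int P\,U'^2=\pi^2\int P\nu^2+\pi L\re g(z)^2\le CL .
\]
Thus \(\int P|U'|\le CL\), and \eqref{eq:improve} follows.

\emph{Step 2: descent through the scales.}
Fix \(y\) and \(L\). Let \(L_l=Le^{l\epsilon/(2\pi)}\), for those integers
\(l\ge0\) with \(L_l\le\kappa t\). With probability at least
\(1-CL^{-1/6}\), we have \(D(\nu)\le Kt\) and
\(Y_{y+\mathrm iL_l}\le L_l^{11/6}\) for all \(l\). Work on this event.

At the largest scale, \(|g|\le Ct^{-1/2}\le\epsilon\) by
\eqref{eq:coercive}. If \(|g(y+\mathrm iL_l)|\le\epsilon\), then
\eqref{eq:improve} improves this to \(CL_l^{-1/12}\). This is at most
\(\epsilon/2\) once \(L\) exceeds a constant. Since
\(|g'(z)|\le\pi/\im z\), the values of \(g\) at successive scales differ by
at most \(\epsilon/2\). The induction therefore reaches \(l=0\). As
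\(|\im g|\le\pi\) everywhere, we conclude that
\[
 \E|\im g(y+\mathrm iL)|\le CL^{-1/12}\qquad(1\le L\le\kappa t).
\]

\emph{Step 3: intervals.}
The function \(\pi^{-1}\im g(\cdot+\mathrm iL)\) is the convolution of
\(\nu\) with the Cauchy kernel of scale \(L\). For \(L\le|j|\), this
convolution changes the indicator of an interval of length \(|j|\) by at
most \(CL\log(2|j|/L)\) in \(L^1\). For \(|j|\le\kappa t\) we obtain
\[
 \E\Bigl|\int_k^{k+j}\nu\Bigr|\le C|j|L^{-1/12}+CL\log(2|j|/L).
\]
Choose \(L=|j|^{12/13}\). For \(|j|>\kappa t\), smooth the indicator on the
unit scale and apply the Cauchy--Schwarz inequality to the Fourier
transforms. This gives
\(|\int_k^{k+j}\nu|\le C+C\sqrt{D(\nu)\log|j|}\), which suffices when
\(D(\nu)\le Kt\). The complementary event contributes at most
\(Ct^2e^{-t}\).
\end{proof}

\section{Bulk limits}\label{sec:limits}

\subsection{The energy of one box}

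Suppose that exactly one of the sites \(k-1,k\) is occupied. Let
\(\Delta_k\) be the energy with the particle at \(k\), minus the energy with
the particle at \(k-1\). It depends only on the other sites. For
partitions, listing the hooks that change gives
\begin{equation}\label{eq:box}
 \Delta_k=\sum_{r\ge1}\ell_r(1-\eta_{k-1-r}+\eta_{k+r})-\log t .
\end{equation}
In the same way, the corresponding difference of the term \(\cR\) in
\eqref{eq:VK} is
\begin{equation}\label{eq:Rbox}
 \sum_{r\ge1}\bigl(\vartheta(r+1)-\vartheta(r)\bigr)
       (\eta_{k+r}-\eta_{k-1-r}).
\end{equation}

\begin{lemma}[Localization of the energy]\label{lem:flip}
Let \(k/t\to x\in(-2,2)\). Under \(\PP_{N,\beta}\), for each \(R\ge1\),
\[
 \limsup_{N\to\infty}
 \E_N\bigl[|\Delta_k-F_0^R(\tau_k\eta)|;\ \eta_{k-1}\ne\eta_k\bigr]
 \le CR^{-1/20}.
\]
\end{lemma}
\begin{proof}
Put \(\theta(s)=\int_0^1(\log|s+r|-\log|s-r|)\dd r\). This function is odd,
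with \(\theta(s)=O(|s|^{-1})\) and \(\theta'(s)=O(s^{-2})\) at infinity.
For integers \(r\ge1\),
\[
 \int_r^{r+1}\theta=\ell_r+\vartheta(r)-\vartheta(r+1).
\]
Expand \eqref{eq:VK} at the configuration with the particle at \(k-1\).
Since \(\Lambda\) vanishes near \(k\), the difference \(\Delta_k\) is the
sum of \(\int\theta(s)\nu(k+s)\dd s\), the self-energy \(\int_0^1\theta\),
and \eqref{eq:Rbox}. The particle at \(k-1\) cancels the self-energy. For
\(r\le R\), the terms containing \(\vartheta\) cancel. Therefore
\[
 \Delta_k-F_0^R(\tau_k\eta)
 =-\int_{|s|\le R+1}\theta(s)\rho_t(k+s)\dd s
  +\int_{|s|>R+1}\theta(s)\nu(k+s)\dd s+O(R^{-2}).
\]
The first integral tends to zero, because \(\theta\) is odd and
\(\rho_t(k+\cdot)\) tends locally uniformly to a constant. Integration by
parts and Proposition~\ref{prop:local} bound the expected modulus of the
second by \(CR^{-1/20}\).
\end{proof}

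\subsection{Removing the size constraint}

\begin{lemma}[Consecutive sizes]\label{lem:size}
We have \(Z_{N+1}/Z_N\to1\). If the functions \(G_N\) are uniformly bounded
and each depends on a bounded number of sites, then
\(\E_{N+1}G_N-\E_NG_N\to0\).
\end{lemma}
\begin{proof}
For any partition put
\[
 A^+=\sum_{|i|\le t}\eta_{i-1}(1-\eta_i)\varphi(\Delta_i),\qquad
 A^-=\sum_{|i|\le t}(1-\eta_{i-1})\eta_i\,\varphi(-\Delta_i).
\]
Both are at most \(2t+1\). By Lemma~\ref{lem:cheap}(i), both are at least
\(c_0t\) when \(\cE\le Kt\), for some \(c_0>0\). By \eqref{eq:box}, adding a
box of content \(j\) changes \(\Delta_i\) by at most \(J(i-j)\) for
\(i\ne j\). It thus changes \(A^\pm\) by \(O(1)\). Put
\[
 \zeta=\frac{\max(A^+,c_0t)}{\max(A^-,c_0t)} .
\]

Write \(\lambda^i\) for \(\lambda\) with a box of content \(i\) added. Call
a uniformly bounded sequence of functions \(G=G_N\) \emph{stable} if
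\(\sup_\lambda\sum_i|G(\lambda^i)-G(\lambda)|=o(t)\), where the sum is over
the addable contents in \([-t,t]\). Products of stable sequences are
stable. The functions in the statement are stable, as are
\(t/\max(A^-,c_0t)\) and all fixed integer powers of \(\zeta\).

Let \(M=N+O(1)\) and let \(G\) be stable. Multiply the identity
\[
 e^{-\beta\cE(\lambda^i)}\varphi(-\Delta_i)
 =e^{-\beta\cE(\lambda)}\varphi(\Delta_i)
\]
by \(G(\lambda^i)/\max(A^-(\lambda^i),c_0t)\). Sum over \(\lambda\vdash M\)
and over the addable \(i\in[-t,t]\). Stability and \eqref{eq:typical} give
\begin{equation}\label{eq:zeta}
 \frac{Z_{M+1}}{Z_M}\,\E_{M+1}G=\E_M[\zeta G]+o(1).
\end{equation}
The ratios \(Z_{M+1}/Z_M\) are bounded above and below. Iterating
\eqref{eq:zeta} with powers of \(\zeta\), we find
\[
 \E_N\zeta^d=Z_{N+d}/Z_N+o(1)\qquad\text{for each fixed }d\in\Z .
\]
For \(\delta>0\) and \(d\ge1\), Lemma~\ref{lem:Z} now gives
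\[
 \limsup_{N\to\infty}\PP_N(|\log\zeta|>\delta)\le2e^{Cd^{2/3}-\delta d}.
\]
Letting \(d\to\infty\) shows that \(\zeta\to1\) in probability. Both claims
follow from \eqref{eq:zeta}.
\end{proof}

Since \(Z_M=e^{-\beta N/2}t^{\beta M}M!^{-\beta}\cZ_{M,\beta}\), the lemma
proves \eqref{eq:ratio}.

\subsection{Proof of Theorem~\ref{thm:bulk}}\label{sec:proof-bulk}

Let \(x\in(-2,2)\) be arbitrary, put \(\rho=\varrho(x)\), and let \(\mu\) be
a subsequential limit of the laws of \(\tau_{k_N}\eta\).
Proposition~\ref{prop:local} gives \(\mu(|u_j|)\le C|j|^{19/20}\). So
\(\mu\) is carried by \(\rho\)-tempered configurations, and
Lemma~\ref{lem:trunc} applies.

Fix \(i\) and put \(k=k_N+i\). For \(G\) not depending on the sites
\(k-1,k\), adding a box gives the exact identity
\[
 \E_N\bigl[G\,\eta_{k-1}(1-\eta_k)\varphi(\Delta_k)\bigr]
 =\frac{Z_{N+1}}{Z_N}\,
  \E_{N+1}\bigl[G\,(1-\eta_{k-1})\eta_k\,\varphi(-\Delta_k)\bigr].
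\]
Take for \(G\) a fixed local function of \(\tau_{k_N}\eta\).
Lemma~\ref{lem:flip} replaces \(\Delta_k\) by \(F_i^R(\tau_{k_N}\eta)\) on
both sides, with error \(O(R^{-1/20})+o(1)\). On the right we apply it at
size \(N+1\); the change of \(t\) in \eqref{eq:box} contributes \(o(1)\).
Lemma~\ref{lem:size} then replaces the ratio by \(1\) and \(\E_{N+1}\) by
\(\E_N\). Letting \(N\to\infty\) and then \(R\to\infty\) gives
\eqref{eq:gibbs}.

Thus \(\mu\) is a \((\beta,\rho)\)-Gibbs state. Since \(\varrho\) takes every
value in \((0,1)\), this proves the existence assertion of
Theorem~\ref{thm:unique}. If \(x\notin\mathcal X_\beta\), uniqueness gives
\(\mu=\mu_{\beta,\rho}\), and the whole sequence converges.

For several sequences at diverging distances, \(G\) may also depend on
finitely many sites near the other sequences. In any joint subsequential
limit, the conditional law of one configuration given the others is
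therefore a Gibbs state almost surely. By uniqueness it is deterministic.
This proves independence. \qed

\begin{remark}[A fixed inner diagram]\label{rem:skew}
Fix a partition \(\alpha\), and let \(f^{\lambda/\alpha}\le f^\lambda\)
count the standard skew tableaux. On \(\{\cE\le Kt\}\), the term
\(\int\nu\Lambda\) in \eqref{eq:VK} forces the first row and column to have
length \(O(t)\). Vershik and Kerov \cite{VK81} proved that
\(f^{\lambda/\alpha}/f^\lambda\to f^\alpha/|\alpha|!\) whenever both lengths
are \(o(|\lambda|)\). The law proportional to
\((f^{\lambda/\alpha})^\beta\) on partitions of \(N\) is therefore within
total variation distance \(o(1)\) of \(\PP_{N,\beta}\), and
Theorem~\ref{thm:bulk} holds for it. The case \(\beta=1\) is the
fixed-prefix Gelfand measure of \cite{HX1}.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:coulomb}}

Take \(S=[0,t]\), and put \(\rho_t(s)=\varrho_{n/t}(s/t)\) on \(S\). Put
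\[
 \Lambda(s)=-\int\log|s-s'|\,\rho_t(s')\dd s'+tV(s/t)-\Lambda_0 .
\]
The Euler--Lagrange conditions provide a constant \(\Lambda_0\) such that,
almost everywhere on \(S\), \(\Lambda\ge0\) where \(\rho_t<1\) and
\(\Lambda\le0\) where \(\rho_t>0\). The \(L^2\) bound for the Hilbert
transform gives \(\int_S|\Lambda'|\le Ct\). Together with the hypothesis on
\(\varrho_{n/t}\), this proves (H1).

The weight \eqref{eq:coulomb} is proportional to \(e^{-\beta\cE}\), where
\(\cE=\frac12D(\nu)+\int\nu\Lambda+\cR\) and now
\[
 \cR=-\sum_{a<b}\eta_a\eta_b\,\vartheta(b-a)+\sum_a\eta_ae_a,\qquad
 e_a=tV(a/t)-\int_a^{a+1}tV(s/t)\dd s .
\]
The \(e_a\) are bounded, and \(e_a-e_{a-1}\to0\) uniformly because \(V'\)
is uniformly continuous. So \(|\cR|\le Ct\), equation \eqref{eq:jump} holds,
and the one-step difference of \(\cR\) is \eqref{eq:Rbox} plus \(o(1)\).

Consider the configuration with \(\lfloor\int_0^a\rho_t\rfloor\) particles
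in \([0,a)\) for each integer \(a\). Its primitive \(v(s)=\int_0^s\nu\) is
bounded by \(2\) and vanishes outside \(S\). Hence
\(D(\nu)\le C\|v\|_2\|\nu\|_2\le Ct\) and \(\int\nu\Lambda\le Ct\). There
are at most \(2^t\) configurations, so (H2) follows. Moves within \(S\)
preserve the state space. The proof of Corollary~\ref{cor:exchange}, with
the ratio of partition functions equal to one, gives (H3).

Proposition~\ref{prop:local} therefore applies, and so does the proof of
Lemma~\ref{lem:flip}. The identity in Section~\ref{sec:proof-bulk} now holds
with the same law on both sides and no prefactor. Every subsequential limit
is thus a \((\beta,\rho)\)-Gibbs state, and Theorem~\ref{thm:unique}
identifies it. \qed

\section{Conclusion and future directions}\label{sec:conclusion}

The bulk limit theorem for the Plancherel measure extends to every
\(\beta>0\), outside a finite set of positions that is empty for
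\(\beta\le8\). The limit \(\mu_{\beta,\rho}\) is characterized by its
conditional probabilities and is shared by the discrete Coulomb gases. The
condition \(\beta\le2q^2\) is used only in Proposition~\ref{prop:deloc},
where a defect of height \(1/q\) is weighed against the choices of its
position.

Three questions remain. The first is whether uniqueness fails for every
\(\beta>2q^2\). The second is whether the \(\beta\)-Plancherel measure
converges at the points of \(\mathcal X_\beta\); we have shown only that its
limit points there are Gibbs states. The third is to find the exact growth
of the number variance and the decay of correlations of
\(\mu_{\beta,\rho}\), in particular at \(\beta=2q^2\).

\end{document}
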